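\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\el}{\mathsf e}
\newcommand{\mE}{\mathsf E}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\res}{\operatorname{res}}
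\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Strong Banach property $(T)$ in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Strong Banach property~$(T)$ controls invariant vectors and first cohomology. For higher-rank lattices, vanishing theorems are known in higher degrees too, but only in a bounded range. We prove that the unit group of the Leavitt algebra $L_{\F_2}(1,2)$, an infinite finitely generated simple group, has strong Banach property~$(T)$ for every class of Banach spaces of uniformly nontrivial type. Moreover, its cohomology vanishes in every positive degree, with coefficients in any representation of small exponential growth on such a space. The growth exponent does not depend on the degree. In particular, the group has the higher Kazhdan property $[T_n]$ for all $n$.
\end{abstract}

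\maketitle

\section{Introduction}

A finite group can be averaged over. Each of its representations on a Banach space therefore has a projection onto the invariant vectors and no cohomology in positive degrees. Rigidity properties of infinite groups recover parts of this statement. Kazhdan's property~$(T)$ recovers it for unitary representations in degrees zero and one, and it has been strengthened in two directions.

The first direction enlarges the class of representations. Bader, Furman, Gelander, and Monod \cite{BFGM} treated isometric representations on Banach spaces. Lafforgue \cite{Laf08,Laf09} allowed the norms to grow at a small exponential rate. He proved the resulting strong Banach property~$(T)$ for $\SL_3$ over non-Archimedean local fields and all spaces of nontrivial type, and Liao \cite{Liao} extended this to the other simple groups of higher rank over these fields. Real groups and non-uniform lattices were handled in \cite{dlS16,dLdS,dlS19}, with further hypotheses on the spaces in the real case. Yao \cite{Yao} recently removed these hypotheses for $\SL_3(\R)$ and its lattices. Beyond algebraic groups, L\'ecureux, de la Salle, and Witzel \cite{LdSW} proved strong property~$(T)$ for cocompact $\widetilde A_2$-lattices. Oppenheim \cite{Opp} proved a weaker, robust form of it for certain Steinberg groups and classes of spaces.

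The second direction raises the degree, and goes back to Garland \cite{Gar}. In the terminology of Bader and Sauer \cite{BS}, a group has property $[T_n]$ if its cohomology with unitary coefficients vanishes in degrees $1,\dots,n$. Vanishing theorems below the rank are known for lattices in simple groups, with unitary coefficients \cite{BS} and with certain Banach coefficients \cite{BBBS}. Marchionna \cite{Mar} established $[T_n]$, in a range of degrees depending on the group, for twin building lattices. For lattices some restriction on the degree is to be expected. For instance, a torsion-free cocompact lattice in a simple Lie group has nonzero cohomology in the top degree, by Poincar\'e duality.

This raises the question of whether an infinite finitely generated group can be rigid in both directions at once, with no restriction on the degree. We show that it can. We use the following form of Lafforgue's definition (see \cite[Definition~1.1]{dlS16}), with an exponent that is uniform over the class of spaces.

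\begin{definition}\label{def:strong}
Let $\Gamma$ be a finitely generated group with word length $|\cdot|$. A representation $\pi$ of $\Gamma$ on a Banach space has \emph{growth at most $\varepsilon$} if $\sup_g e^{-\varepsilon|g|}\|\pi(g)\|<\infty$.

The group has \emph{strong Banach property~$(T)$} with respect to a class $\cE$ of complex Banach spaces if there are $\varepsilon>0$ and finitely supported symmetric probability measures $m_d$ on $\Gamma$ with the following property. Whenever $\pi$ has growth at most $\varepsilon$ on some $E\in\cE$, the operators $\pi(m_d)$ converge in norm to a projection onto $E^\Gamma$.
\end{definition}

Every length function on $\Gamma$ is dominated by a multiple of $|\cdot|$, so nothing is lost by using the word length. We say that $\cE$ has \emph{type $>1$} if its members have a common Rademacher type larger than one, with a common constant.

Fix a prime $p$ and put $\F=\F_p$. The Leavitt algebra $L=L_\F(1,2)$ is the $\F$-algebra with generators $s_0,s_1,s_0^*,s_1^*$ and relations
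\[
s_i^*s_j=\delta_{ij},\qquad s_0s_0^*+s_1s_1^*=1.
\]
Its unit group $G=L^\times$ is infinite and finitely generated, and it is simple when $p=2$ (see Section~\ref{sec:prelim}). Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $\cE$ be a class of type $>1$. Then $G$ has strong Banach property~$(T)$ with respect to $\cE$. Moreover, there is $\varepsilon>0$ such that
\[
H^n(G,E)=0\qquad\text{for all }n\ge1
\]
for every representation of $G$ of growth at most $\varepsilon$ on a space $E\in\cE$.
\end{theorem}

Here $H^n$ is ordinary, unreduced group cohomology. The hypothesis on the type cannot be dropped: for any infinite group, $g\mapsto\delta_g-\delta_1$ is a nontrivial cocycle with values in the $\ell^1$ functions of sum zero.

\begin{corollary}\label{cor:main}
There is an infinite finitely generated simple group whose cohomology vanishes in all positive degrees for every uniformly bounded representation on a Banach space of nontrivial type. In particular, it has property $[T_n]$ for every $n$.
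\end{corollary}

The corollary covers all uniformly convex spaces. The first assertion of Theorem~\ref{thm:main} holds for a much larger family of groups.

\begin{theorem}\label{thm:EL}
Let $R$ be a finitely generated $\F$-algebra containing $L$ as a unital subalgebra, and let $n\ge3$. The group $\EL_n(R)$ generated by the elementary matrices has strong Banach property~$(T)$ with respect to every class of type $>1$.
\end{theorem}

The proof of Theorem~\ref{thm:EL} starts from the method of angles between finite subgroups, due to Dymara and Januszkiewicz \cite{DJ}. Ershov and Jaikin-Zapirain \cite{EJ} applied it to elementary groups, and Oppenheim \cite{Opp} adapted it to Banach spaces. The method needs the angles to be small compared with a power of the norm of the representation. A fixed family of subgroups therefore cannot cope with the arbitrary multiplicative constant allowed in Definition~\ref{def:strong}.

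Our approach is to use a different generating family at every scale. For each $d$ we construct a field of order $p^d$ in $R$ whose elementary matrices all have word length $O(d)$. This gives three finite subgroups that generate $\EL_3(R)$, and any two of them generate a Heisenberg group of radius $O(d)$. As in \cite{Laf09,Liao,Yao}, nontrivial type enters through the decay of finite Fourier transforms. We work with $r\times r$ matrices over the field, where $r$ depends on $\cE$. The decay then survives summation over the central characters, and the averaging projections commute up to an error that is exponentially small in $d$.

The passage to higher degrees rests on an exact identity. Each nonzero idempotent $e\in L$ defines a corner subgroup $G_e\cong G$, with a projection $Q_e$ onto its invariant vectors. We prove that
\begin{equation}\label{eq:product}
Q_{a+b}\,Q_{b+c}=Q_{a+b+c}
\end{equation}
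whenever $a,b,c$ are nonzero orthogonal idempotents. As in \cite{BS}, we then argue by induction on the degree, using an action on a highly connected complex. Ours is modelled on the complex used by Szymik and Wahl \cite{SW} for Thompson's group $V$. The identity \eqref{eq:product} shows that a class of minimal positive degree is detected on any corner. The restriction of such a class to a diagonal subgroup is a sum of three terms, each supported on one block. The sum is invariant under scalar matrices, and a variant of \eqref{eq:product} then forces each term to vanish.

Along the way we need that $G$ is acyclic over $\CC$. This follows from \cite{ABC} by the method of \cite{SW}. We believe that integral acyclicity has also been announced recently for $p=2$, and we claim no novelty for trivial coefficients.

Section~\ref{sec:prelim} collects the background. Section~\ref{sec:averaging} proves two estimates for averaging operators. Section~\ref{sec:fields} constructs the finite fields and the projection onto invariant vectors. Section~\ref{sec:corners} establishes \eqref{eq:product}, and Section~\ref{sec:frames} studies restriction to corners. The proofs of the main results are completed in Section~\ref{sec:proofs}.

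\section{Preliminaries}\label{sec:prelim}

All Banach spaces are complex. A space $E$ has Rademacher type $\theta\in[1,2]$ with constant $T$ if
\[
\Bigl(\E_{\pm}\Bigl\|\sum_j\pm v_j\Bigr\|^2\Bigr)^{1/2}\le T\Bigl(\sum_j\|v_j\|^\theta\Bigr)^{1/\theta}
\]
for all finite families $(v_j)$ in $E$. Throughout, $\E$ denotes the average over a finite set. We use type only through the following consequence of Bourgain's Hausdorff--Young inequality; see also \cite{Laf09}.

\begin{theorem}[Bourgain \cite{Bou}]\label{thm:bourgain}
Let $\cE$ be a class of type $>1$. There are $C_0,\eta>0$ such that, for every $E\in\cE$, every finite abelian group $A$, and every $f:A\to E$,
\[
\Bigl(\E_{\chi\in\widehat A}\bigl\|\E_{a\in A}\chi(a)f(a)\bigr\|^2\Bigr)^{1/2}
\le C_0|A|^{-\eta}\bigl(\E_{a\in A}\|f(a)\|^2\bigr)^{1/2}.
\]
\end{theorem}

We fix $\cE$, $C_0$, and $\eta$ for the rest of the paper.

Let $\pi$ be a representation of a group $\Gamma$ on $E$, and let $S\le\Gamma$. A \emph{Kazhdan projection} for $S$ is an operator $Q_S$ with two properties. It is a norm limit of operators $\pi(\mu)$, where the $\mu$ are finitely supported probability measures on $S$. It also satisfies $\pi(g)Q_S=Q_S\pi(g)=Q_S$ for all $g\in S$. An operator commuting with $\pi(S')$ acts on $H^n(S',E)$, and we denote this action by the same symbol.

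\begin{lemma}\label{lem:kazhdan}
Suppose that $S$ has a Kazhdan projection $Q_S$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $Q_S$ is unique and projects onto $E^S$. Also $\pi(g)Q_S\pi(g)^{-1}=Q_{gSg^{-1}}$ for $g\in\Gamma$.
\item If $S\le S_1$ and $Q_{S_1}$ exists, then $Q_SQ_{S_1}=Q_{S_1}Q_S=Q_{S_1}$.
\item If $S'\le\Gamma$ centralizes $S$, then $Q_S$ fixes every class in the image of the restriction map $H^n(\Gamma,E)\to H^n(S',E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a probability measure $\mu$ on $S$ we have $\pi(\mu)Q_{S_1}=Q_{S_1}\pi(\mu)=Q_{S_1}$. Taking limits gives (2), and the case $S_1=S$ gives uniqueness. The rest of (1) is immediate.

Let $\gamma\in H^n(S',E)$ be a restricted class. Inner automorphisms act trivially on $H^n(\Gamma,E)$, so $\pi(g)\gamma=\gamma$ for $g\in S$. Choose $\mu$ with $\|\pi(\mu)-Q_S\|<1$. Then $W=1-\pi(\mu)+Q_S$ is invertible and commutes with $\pi(S')$. Since $W(1-Q_S)=1-\pi(\mu)$, we get $(1-Q_S)\gamma=0$.
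\end{proof}

We turn to the Leavitt algebra. For a binary word $w=w_1\cdots w_k$, put $s_w=s_{w_1}\cdots s_{w_k}$ and $s_w^*=s_{w_k}^*\cdots s_{w_1}^*$. The elements $s_vs_w^*$ span $L$, and $s_v^*s_w=0$ unless one of $v,w$ is a prefix of the other. We use three known facts.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item Every nonzero finitely generated projective right $L$-module is isomorphic to $L$ \cite[Section~6]{Ber}.
\item $K_i(L)=0$ for all $i$ \cite{ABC}. In particular, the stable group $\bigcup_m\GL_m(L)$ is acyclic.
\item $\GL_3(L)=\EL_3(L)$. Indeed, $L$ is purely infinite simple. By \cite[Section~2]{AGP}, its invertible matrices are therefore products of elementary and diagonal ones, and $(L^\times)^{\mathrm{ab}}=K_1(L)=0$. Whitehead's lemma gives the claim.
\end{enumerate}

A \emph{frame} is a pair $(x,x^*)$ of elements of $L$ with $x^*x=1$. The star is only part of the name. The \emph{idempotent} of the frame is $xx^*$, and by (L1) every nonzero idempotent arises in this way. Frames $(x,x^*)$ and $(y,y^*)$ are \emph{orthogonal} if $x^*y=y^*x=0$. A family of orthogonal frames is \emph{complete} if its idempotents sum to $1$. Complete families of every finite size exist. If $R\supseteq L$ is a unital algebra extension, a complete family $(x_i,x_i^*)_{i\le k}$ gives a ring isomorphism
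\begin{equation}\label{eq:matrix}
M_k(R)\to R,\qquad (m_{ij})\mapsto\sum_{i,j}x_im_{ij}x_j^*.
\end{equation}
In particular $G\cong\EL_3(L)$. Since $L$ is a simple exchange ring \cite{Ara} with center $\F$, the normal subgroup theorem of \cite{Pre} shows that $G$ is simple when $p=2$. Simplicity plays no role in the proofs.

The group $G$ acts on frames by $g\cdot(x,x^*)=(gx,x^*g^{-1})$. It is transitive on ordered complete families of a given size, since $g=\sum_iy_ix_i^*$ carries $(x_i,x_i^*)_i$ to $(y_i,y_i^*)_i$. By (L1), it is also transitive on ordered incomplete orthogonal families of a given size.

The \emph{corner} of a nonzero idempotent $e=xx^*$ is $G_e=\{g\in G:g-1\in eLe\}$. The map
\begin{equation}\label{eq:corner}
G\to G_e,\qquad h\mapsto xhx^*+1-e,
\end{equation}
is an isomorphism. All corners with $e\ne1$ are conjugate in $G$. For idempotents, $b\le e$ means $be=eb=b$.

\section{Estimates for averaging operators}\label{sec:averaging}

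\subsection{Heisenberg groups}

The following estimate is of the kind used in \cite{Laf09}.

\begin{lemma}\label{lem:heis}
Let $K$ be a field of order $q$, and let $r\ge1$. Let $A,B:K^r\to\Gamma$ and $Z:K\to\Gamma$ be homomorphisms. Assume that $Z(K)$ commutes with the images of $A$ and $B$, and that
\[
A(\alpha)B(\beta)=Z(\alpha\cdot\beta)B(\beta)A(\alpha)\qquad(\alpha,\beta\in K^r).
\]
Let $\pi$ be a representation of $\Gamma$ on $E\in\cE$, of norm at most $M$ on the subgroup generated by the three images. Write $P_A,P_B,P_Z$ for the averages of $\pi$ over these images. Then
\[
\|P_BP_A(1-P_Z)\|,\ \|P_AP_B(1-P_Z)\|\le C_0M^3q^{1-\eta r}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a nontrivial additive character of $K$, and put $P_\chi=\E_\gamma\overline{\chi(\gamma)}\pi(Z(\gamma))$. For $v_0\in E$, set $v=P_AP_\chi v_0$ and $w=P_Bv$. Then $\|v\|\le M\|v_0\|$ and
\[
\pi(A(\alpha))w=\E_\beta\,\chi(\alpha\cdot\beta)\,\pi(B(\beta))v.
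\]
As $\alpha$ varies, $\beta\mapsto\chi(\alpha\cdot\beta)$ runs once through the characters of $K^r$. By Theorem~\ref{thm:bourgain},
\[
\|w\|\le M\bigl(\E_\alpha\|\pi(A(\alpha))w\|^2\bigr)^{1/2}\le C_0M^2q^{-\eta r}\|v\|.
\]
Summing over the nontrivial characters $\chi$ gives the first bound. The second follows by exchanging $A$ and $B$ and inverting $Z$.
\end{proof}

\subsection{Almost commuting projections}

Next we give a version of Oppenheim's convergence criterion \cite{Opp} whose constants are polynomial in the norms of the projections.

\begin{lemma}\label{lem:angles}
Let $P_1,P_2,P_3$ be projections on a Banach space, of norm at most $M$, where $M\ge1$. For $i\ne j$ let $P_{ij}=P_{ji}$ be a projection with
\[
P_iP_{ij}=P_{ij}P_i=P_{ij},\qquad\|P_iP_j-P_{ij}\|\le\delta.
\]
Assume that $800M^6\delta\le1$, and put $T=P_1P_2P_3$. Then $T^m$ converges in norm to an operator $Q$ with $P_iQ=QP_i=Q$ for all $i$, and $\|T-Q\|\le4800M^9\delta$.
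\end{lemma}

\begin{proof}
Put $\Delta(v)=\max_i\|v-P_iv\|$ and $D_{ij}=P_iP_j-P_{ij}$. Since $D_{ij}P_{ij}=0$,
\[
v-P_{ij}v=(v-P_iP_jv)+D_{ij}(v-P_{ij}v).
\]
Hence $\|v-P_{ij}v\|\le2\|v-P_iP_jv\|\le4M\Delta(v)$, and so $\|D_{ij}v\|\le4M\delta\Delta(v)$. From the identity $(1-P_j)P_i=(1-P_j)P_i(1-P_j)+(1-P_j)D_{ij}$ we obtain
\begin{equation}\label{eq:defect}
\|(1-P_j)P_iv\|\le2M^2\|(1-P_j)v\|+8M^2\delta\Delta(v).
\end{equation}
In particular $\Delta(P_iv)\le6M^2\Delta(v)$. Applying \eqref{eq:defect} to $P_3v$ and to $P_2P_3v$ gives
\begin{gather*}
\|(1-P_3)P_2P_3v\|\le48M^4\delta\Delta(v),\\
\|(1-P_2)Tv\|\le288M^6\delta\Delta(v),\qquad
\|(1-P_3)Tv\|\le384M^6\delta\Delta(v).
\end{gather*}
As $(1-P_1)T=0$, we conclude that $\Delta(Tv)\le\theta\Delta(v)$ with $\theta=400M^6\delta\le1/2$.

We also have $\|v-Tv\|\le3M^2\Delta(v)$ and $\Delta(v)\le2M\|v\|$. Thus $\|T^{m+1}-T^m\|\le6M^3\theta^m$. The limit $Q$ therefore exists, with $\|T-Q\|\le12M^3\theta$ and $P_iQ=Q$. The same argument for the adjoint projections gives $QP_i=Q$.
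\end{proof}

\section{Finite fields of linear word length}\label{sec:fields}

In this section $R\supseteq L$ is as in Theorem~\ref{thm:EL}, and $\Gamma=\EL_3(R)$. Write $\el_{ij}(x)$ for the elementary matrices. For distinct $i,j,k$ we have $[\el_{ik}(x),\el_{kj}(y)]=\el_{ij}(xy)$, so $\Gamma$ is finitely generated.

\subsection{A length function on the ring}

Put $\lambda(x)=\max_{i\ne j}|\el_{ij}(x)|$. Then
\[
\lambda(x+y)\le\lambda(x)+\lambda(y),\qquad\lambda(xy)\le2\lambda(x)+2\lambda(y).
\]
Consider a family of elements of $R$ depending on an integer $d$ and possibly on other parameters. We call it \emph{short} if $\lambda\le cd$ on the family, with $c$ independent of $d$ and of the parameters. Sums and products of a fixed number of short families are short.

The element $\tau=s_{00}s_0^*+s_{01}s_{10}^*+s_1s_{11}^*$ is a unit of $L$. For $i\ge0$ put
\[
\xi_i=\tau^is_{01}=s_0^{i+1}s_1,\qquad\xi_i^*=s_{01}^*\tau^{-i}=s_1^*(s_0^*)^{i+1}.
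\]
These are orthogonal frames.

\begin{lemma}\label{lem:horner}
Fix $k,l\in\Z$ and a finite set $\Xi\subset R$. There is a constant $c$ such that
\[
\lambda\Bigl(\sum_{i=0}^{m-1}\tau^{ki}x_i\tau^{li}\Bigr)\le cm\qquad(m\ge1,\ x_i\in\Xi).
\]
\end{lemma}

\begin{proof}
The diagonal matrices with entries $\tau,\tau^{-1},1$, in any order, lie in $\Gamma$ by Whitehead's lemma. Conjugating by them shows that multiplication by $\tau^{\pm1}$ on either side changes $\lambda$ by a bounded amount. The sum has the form $x_0+\tau^ky\tau^l$, where $y$ is a similar sum with $m-1$ terms. The claim follows by induction.
\end{proof}

\subsection{Construction of the fields}

\begin{proposition}\label{prop:fields}
For $d\ge3$ there are an isomorphism of $\F$-algebras $\Phi:M_d(R)\to R$, a subfield $K\subset M_d(\F)$ of order $p^d$, and a matrix $\sigma\in\GL_d(\F)$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
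\item $\sigma\alpha=\alpha^p\sigma$ for $\alpha\in K$, and $K$ and $\sigma$ generate $M_d(\F)$.
\item The elements $\Phi(\alpha)$ for $\alpha\in K$, the element $\Phi(\sigma)$, and the element $\Phi(xI_d)$ for any fixed $x\in R$ are short.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a monic irreducible $f\in\F[X]$ of degree $d$. Let $K=\F[X]/(f)$ act on itself by multiplication, in the basis $1,X,\dots,X^{d-1}$, and let $\sigma$ be the Frobenius map. Then (1) follows from the linear independence of field automorphisms.

For a finitely supported matrix $m=(m_{ij})_{i,j\ge0}$ over $R$, put $J(m)=\sum_{i,j}\xi_im_{ij}\xi_j^*$. The map $J$ is additive and multiplicative. We first prove (2) with $J$ in place of $\Phi$. Let $\Pi_m=\sum_{i<m}\xi_i\xi_i^*$ and $D=pd$. By Lemma~\ref{lem:horner}, the following elements are short, for $m\le2D$ and $g\in\F[X]$ of degree at most $D$:
\[
\Pi_m,\qquad g(\tau)\Pi_m,\qquad\tau^{-D}(\Pi_{2D}-\Pi_D),\qquad\sum_{i<d}\xi_{pi}\xi_i^*,\qquad J(xI_d).
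\]
Identify the $i$th basis vector with $X^i$. The second, third, and fourth elements are then the images under $J$ of three linear maps on polynomials of bounded degree. These are multiplication by $g$, the quotient in the division by $X^D$, and the substitution $X\mapsto X^p$.

Write $\lfloor\,\cdot\,\rfloor$ for the polynomial part of a rational function, and let $h=\lfloor X^D/f\rfloor$. If $\deg g<D$, then $g/f-gh/X^D$ has negative degree. Hence
\[
g\bmod f=g-f\,\lfloor gh/X^D\rfloor.
\]
Reduction modulo $f$, on polynomials of degree less than $D$, thus has short image under $J$. Composing it with a multiplication or with the substitution shows that $J(\alpha)$ and $J(\sigma)$ are short.

Now define a complete family of frames $(\zeta_i,\zeta_i^*)_{0\le i<d}$ by
\[
\zeta_i=\xi_i\quad(i\le d-3),\qquad\zeta_{d-2}=s_1,\qquad\zeta_{d-1}=s_0^{d-1}=\tau^{d-2}s_0,
\]
with $\zeta_i^*$ equal to $\xi_i^*$, $s_1^*$, and $s_0^*\tau^{2-d}$, respectively. Let $\Phi$ be the isomorphism \eqref{eq:matrix} for this family. Then
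\[
\Phi(m)=\Bigl(\sum_{i<d}\zeta_i\xi_i^*\Bigr)J(m)\Bigl(\sum_{i<d}\xi_i\zeta_i^*\Bigr).
\]
Each outer factor is $\Pi_{d-2}$ plus two short terms. This proves (2).
\end{proof}

\subsection{The Kazhdan projection}

\begin{theorem}\label{thm:projection}
There are $\varepsilon>0$ and finitely supported symmetric probability measures $m_d$ on $\Gamma$ with the following property. Every representation $\pi$ of growth at most $\varepsilon$ on a space $E\in\cE$ has a Kazhdan projection $Q_\Gamma$, and $\|\pi(m_d)-Q_\Gamma\|=O(p^{-d/2})$.
\end{theorem}

\begin{proof}
Fix an integer $r$ with $\eta r\ge2$, a complete family of $r$ frames, and generators $x_1,\dots,x_l$ of $R$. Applying $\Phi$ to each entry and then \eqref{eq:matrix} gives an isomorphism $\Theta:M_r(M_d(R))\to R$. Set
\[
\cK=\Theta(M_r(K)),\quad
Y=\{1,\Theta(\sigma I_r),\Theta(x_1I_{rd}),\dots,\Theta(x_lI_{rd})\},\quad
\cV=\sum_{y\in Y}\cK y.
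\]
Each $y\in Y$ satisfies $y\Theta(m)=\Theta(m^y)y$ for $m\in M_r(K)$, where $m\mapsto m^y$ applies an automorphism of $K$ to the entries. So $\cV$ is a finite $\cK$-bimodule. By Proposition~\ref{prop:fields}, it generates $R$ as a ring and its elements are short.

Consider the finite subgroups
\[
U_1=\el_{12}(\cK),\qquad U_2=\el_{23}(\cK),\qquad U_3=\el_{31}(\cV).
\]
The subgroup they generate contains $\EL_3(\F)$, and hence every $\el_{ij}(\cV)$. The elements $x$ such that it contains every $\el_{ij}(x)$ form a subring. Thus $U_1,U_2,U_3$ generate $\Gamma$.

Each pair generates a finite group $U_{ij}=U_iU_jN_{ij}$, where $N_{ij}$ is central in $U_{ij}$:
\[
N_{12}=\el_{13}(\cK),\qquad N_{23}=\el_{21}(\cV),\qquad N_{31}=\el_{32}(\cV).
\]
There is a constant $\kappa$, independent of $d$, such that these groups lie in the ball of radius $\kappa d$. Put $\varepsilon=(\log p)/(30\kappa)$. If $\|\pi(g)\|\le Ce^{\varepsilon|g|}$ with $C\ge1$, then $\pi$ is bounded on each $U_{ij}$ by $M=Cp^{d/30}$.

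Write $P_S$ for the average of $\pi$ over a finite subgroup $S$, and let $P_i=P_{U_i}$ and $P_{ij}=P_{U_{ij}}$. Then $P_{ij}=P_iP_jP_{N_{ij}}=P_jP_iP_{N_{ij}}$. We claim that
\begin{equation}\label{eq:angle}
\|P_iP_j-P_{ij}\|\le\delta:=r^2(l+2)C_0M^6p^{-d}\qquad(i\ne j).
\end{equation}

Take the pair $U_2,U_3$, and let $\mE_{ab}$ be the matrix units of $M_r(K)$. For $1\le a,b\le r$ and $y\in Y$, define
\begin{gather*}
A(\alpha)=\el_{23}\Bigl(\Theta\Bigl(\sum_k\alpha_k\mE_{ak}\Bigr)\Bigr),\qquad
B(\beta)=\el_{31}\Bigl(\Theta\Bigl(\sum_k\beta_k\mE_{kb}\Bigr)y\Bigr),\\
Z(\gamma)=\el_{21}\bigl(\Theta(\gamma\mE_{ab})y\bigr).
\end{gather*}
These maps satisfy the hypotheses of Lemma~\ref{lem:heis}. Since $P_2=P_2P_A$ and $P_3=P_BP_3$,
\[
\|P_2P_3(1-P_Z)\|=\|P_2\,P_AP_B(1-P_Z)\,P_3\|\le C_0M^5p^{-d}.
\]
List the subgroups $Z(K)$ obtained in this way as $Z_1,Z_2,\dots$. There are at most $r^2(l+2)$ of them, and they generate $N_{23}$. Now
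\[
1-P_{N_{23}}=\sum_\nu(1-P_{Z_\nu})P_{Z_1\cdots Z_{\nu-1}},
\]
and the last factor in each term has norm at most $M$. This gives \eqref{eq:angle} for $P_2P_3$, and likewise for $P_3P_2$. For the pair $U_1,U_2$, use only $y=1$. For the pair $U_3,U_1$, place the factor $y$ in $A$, and precompose $B$ with the inverse of the automorphism of $K$ attached to $y$. This proves the claim.

Since $M^9\delta=O(C^{15}p^{-d/2})$, Lemma~\ref{lem:angles} applies for large $d$. The limit $Q$ of $(P_1P_2P_3)^m$ is invariant on both sides under $U_1,U_2,U_3$, and hence under $\Gamma$. So $Q=Q_\Gamma$, which does not depend on $d$ by Lemma~\ref{lem:kazhdan}. Thus $\|P_1P_2P_3-Q_\Gamma\|=O(p^{-d/2})$, and the same holds for $P_3P_2P_1$. It remains to take
\[
m_d=\tfrac12(\nu_1*\nu_2*\nu_3+\nu_3*\nu_2*\nu_1),
\]
where $\nu_i$ is the uniform measure on $U_i$.
\end{proof}

\section{A product formula for the projections of corners}\label{sec:corners}

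We return to $G=L^\times$. For nonzero orthogonal idempotents $a,c$, define the parabolic subgroup
\[
P(a,c)=(G_a\times G_c)\ltimes(1+aLc).
\]

\begin{lemma}\label{lem:exist}
There is $\varepsilon_1>0$ with the following property. In every representation of $G$ of growth at most $\varepsilon_1$ on a space in $\cE$, all the subgroups $G_e$ and $P(a,c)$ have Kazhdan projections.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the algebra of upper triangular $2\times2$ matrices over $L$. It is finitely generated and contains $L$ unitally. We have $\EL_3(\mathcal T)=(\EL_3(L)\times\EL_3(L))\ltimes N$, where $N$ is an additive subgroup of $M_3(L)$. This subgroup contains $x\mE_{ij}$ for all $x\in L$ and $i\ne j$, and it is stable under left multiplication by $\EL_3(L)$. Since $(\el_{ji}(1)-1)x\mE_{ij}=x\mE_{jj}$, we get $N=M_3(L)$. Splitting each of $a$ and $c$ into three frames and using (L3), we conclude that $P(a,c)\cong\EL_3(\mathcal T)$.

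Theorem~\ref{thm:projection} thus applies to each of the subgroups in question. They fall into at most four conjugacy classes, according to whether $e$ or $a+c$ equals $1$. On a fixed representative of each class, the word length of $G$ is at most a multiple of the intrinsic word length. This gives $\varepsilon_1$ for the representatives, and conjugation gives the other projections.
\end{proof}

Write $Q_e=Q_{G_e}$. The next lemma uses the fact that a nonzero idempotent has room for Heisenberg groups of every rank.

\begin{lemma}\label{lem:absorb}
There is $\varepsilon\in(0,\varepsilon_1]$ such that the following holds for every representation $\pi$ of $G$ of growth at most $\varepsilon$ on a space in $\cE$. Let $b,e,f$ be idempotents with $b\ne0$, $b\le e$, and $b\le f$. Let $y\in(e-b)L$ and $y'\in L(f-b)$ satisfy $y'y=0$. Then
\[
Q_e\pi(1+yy')Q_f=Q_eQ_f,\qquad Q_f\pi(1+yy')Q_e=Q_fQ_e.
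\]
\end{lemma}

\begin{proof}
If $b=1$ then $y=0$, so assume that $b\ne1$. Choose orthogonal frames $(w_k,w_k^*)_{k\le3}$ whose idempotents sum to $b$. They define an isomorphism $\iota:\EL_3(L)\to G_b$ with $\iota(\el_{ij}(x))=1+w_ixw_j^*$. All such triples of frames are conjugate in $G$. Hence $|\iota(g)|\le\kappa|g|+c$, where $\kappa$ does not depend on $b$.

For $N\ge1$ and $\alpha,\beta\in\F^N$, put $\rho_\alpha=\sum_{i<N}\alpha_i\xi_i^*$ and $\rho'_\beta=\sum_{i<N}\beta_i\xi_i$. Define
\[
A(\alpha)=1+y\rho_\alpha w_2^*\in G_e,\qquad B(\beta)=1+w_2\rho'_\beta y'\in G_f,\qquad Z(\gamma)=1+\gamma yy'.
\]
We have $w_k^*y=y'w_k=y'y=0$ and $\rho_\alpha\rho'_\beta=\alpha\cdot\beta$. So these maps satisfy the hypotheses of Lemma~\ref{lem:heis}, with $K=\F$ and $r=N$. Moreover,
\[
A(\alpha)=\bigl[1+yw_1^*,\ \iota(\el_{12}(\rho_\alpha))\bigr],\qquad
B(\beta)=\bigl[\iota(\el_{21}(\rho'_\beta)),\ 1+w_1y'\bigr].
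\]
By Lemma~\ref{lem:horner}, the Heisenberg group lies in the ball of radius $\kappa'N+c'$. Here $c'$ does not depend on $N$, and $\kappa'$ depends only on the word length of $G$.

Choose $\varepsilon\le\varepsilon_1$ with $3\varepsilon\kappa'<\eta\log p$. Lemma~\ref{lem:heis} then shows that $\|P_AP_B(1-P_Z)\|\to0$ as $N\to\infty$. With $z=1+yy'$ we have, for every $N$,
\[
Q_e(1-\pi(z))Q_f=Q_e\,P_AP_B(1-P_Z)\,(1-\pi(z))Q_f.
\]
The left side does not depend on $N$, so it is zero. The second identity follows in the same way, using $P_BP_A$.
\end{proof}

For the rest of this section, $\pi$ is as in Lemma~\ref{lem:absorb}.

\begin{proposition}\label{prop:product}
If $a,b,c$ are nonzero orthogonal idempotents, then $Q_{a+b}Q_{b+c}=Q_{a+b+c}$.
\end{proposition}

\begin{proof}
Put $e=a+b$ and $f=b+c$. We claim that
\begin{equation}\label{eq:absorb}
Q_e\pi(1+x)Q_f=Q_eQ_f\qquad(x\in aLc\cup cLa).
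\end{equation}
For $x\in aLc$, this is the first identity of Lemma~\ref{lem:absorb} with $y=x$ and $y'=c$. For $x\in cLa$, it is the second identity with $e$ and $f$ exchanged, $y=x$, and $y'=a$.

Let $P$ be $P(e,c)$ or $P(c,e)$. Every element of $P$ has the form $g(1+x)h$, with $g\in G_e$, $h\in G_f$, and $x$ as in \eqref{eq:absorb}. Hence $Q_e\pi(w)Q_f=Q_eQ_f$ for all $w\in P$. Averaging over $w$ and passing to the limit gives
\[
Q_eQ_f=Q_eQ_PQ_f=Q_PQ_f.
\]
The range of $Q_eQ_f$ is therefore fixed by both parabolic subgroups. Together they contain all elementary matrices for the decomposition $a+b+c$, so they generate $G_{a+b+c}$ by (L3). Thus $Q_eQ_f=Q_{a+b+c}Q_eQ_f$, which equals $Q_{a+b+c}$ by Lemma~\ref{lem:kazhdan}(2).
\end{proof}

We also need a version for idempotents that do not commute.

\begin{proposition}\label{prop:oblique}
Let $(x_i,x_i^*)_{i\le3}$ be orthogonal frames. Put $\mE_{ij}=x_ix_j^*$ and $e_i=\mE_{ii}$. Let $e=e_1+e_2+e_3+b$, where $b$ is a nonzero idempotent orthogonal to the $e_i$. For $u=(1+\mE_{21})(1+\mE_{13})$ we have
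\[
Q_{e-e_1}\,\pi(u)\,Q_{e-e_j}=Q_e\qquad(j=1,2,3).
\]
\end{proposition}

\begin{proof}
Let $v_1,v_2,v_3$ be the standard basis of $\F^3$, with dual basis $\phi_1,\phi_2,\phi_3$. For a vector $v$ and a linear form $\phi$, put $v\otimes\phi=\sum_{i,j}\phi_i(v)\phi(v_j)\mE_{ij}$. If $\phi(v)=1$, this is an idempotent. We then call $(v,\phi)$ \emph{good} if $Q_{e-e_1}Q_{e-v\otimes\phi}=Q_e$. By Proposition~\ref{prop:product},
\begin{equation}\label{eq:good}
(v,\phi)\text{ is good whenever }\phi_1(v)=0\text{ and }\phi(v_1)=0.
\end{equation}

Let $z=1+w\otimes\psi$ with $\psi(w)=0$. Write $w\otimes\psi=yy'$, where $y=\sum_i\phi_i(w)x_i$ and $y'=\sum_j\psi(v_j)x_j^*$. Then $y'y=0$. The two identities of Lemma~\ref{lem:absorb} give
\[
Q_{e-e_1}Q_{e-v\otimes\phi}=Q_{e-e_1}\pi(z)Q_{e-v\otimes\phi}=Q_{e-e_1}Q_{e-z(v\otimes\phi)z^{-1}}\pi(z)
\]
when $\phi_1(w)=\psi(v)=0$, and when $\phi(w)=\psi(v_1)=0$, respectively. Since $Q_e\pi(z)=Q_e$, goodness is unchanged by the following moves:
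\begin{enumerate}[label=\textup{(\Roman*)}]
\item $(v,\phi)\to(v,\phi-\phi(w)\psi)$, provided $\psi(w)=\phi_1(w)=\psi(v)=0$;
\item $(v,\phi)\to(v+\psi(v)w,\phi)$, provided $\psi(w)=\phi(w)=\psi(v_1)=0$.
\end{enumerate}

The idempotents $ue_ju^{-1}$, for $j=1,2,3$, correspond to the pairs
\[
(v_1+v_2,\ \phi_1-\phi_3),\qquad(v_2,\ \phi_2-\phi_1),\qquad(v_1+v_2+v_3,\ \phi_3).
\]
To the first pair apply (II) with $w=-v_1-v_3$ and $\psi=\phi_2$, and then (I) with $w=-v_3$ and $\psi=\phi_1$. To the second apply (I) with $w=-v_2$ and $\psi=\phi_1$. To the third apply (II) with $w=-v_1$ and $\psi=\phi_3$. The results are
\[
(v_2-v_3,\ -\phi_3),\qquad(v_2,\ \phi_2),\qquad(v_2+v_3,\ \phi_3),
\]
and these are good by \eqref{eq:good}. Hence $Q_{e-e_1}\pi(u)Q_{e-e_j}=Q_e\pi(u)=Q_e$.
\end{proof}

Call a Banach space representation of $G$ \emph{admissible} if all corners have Kazhdan projections and the conclusions of Propositions~\ref{prop:product} and~\ref{prop:oblique} hold. The composition of an admissible representation with a corner embedding \eqref{eq:corner} is again admissible. From now on we use only admissibility, which is why the growth exponent will not depend on the degree.

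\section{Restriction of cohomology to corners}\label{sec:frames}

\subsection{The complex of frames}

Let $X$ be the simplicial complex whose simplices are the finite incomplete families of orthogonal frames. Write $e(v)$ for the idempotent of a vertex $v$. The link of $v$ is isomorphic to $X$: if $(y,y^*)$ is a frame with idempotent $1-e(v)$, then $(x,x^*)\mapsto(yx,x^*y^*)$ is an isomorphism $X\to\lk(v)$.

A \emph{refinement} of a frame $(x,x^*)$ is a frame $(xs_w,s_w^*x^*)$, where $w$ is a word. Refinement preserves orthogonality, and $\lk(v)\subseteq\lk(v')$ if $v'$ refines $v$.

\begin{lemma}\label{lem:separate}
Any two frames have orthogonal refinements.
\end{lemma}

\begin{proof}
We first show that for each $\alpha\in L$ there are words $v,w$ with $s_v^*\alpha s_w=0$. For a long enough word $w_0$, the element $\alpha s_{w_0}$ is a linear combination of elements $s_t$, with $t$ in a finite set $W$ of words. Choose a word $w_1$ of length $k$, where $2^k>|W|$. The cylinders of the words $tw_1$, for $t\in W$, have total measure less than one. So some word $v$ is incomparable with all of them, and $s_v^*\alpha s_{w_0w_1}=0$.

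Given frames $(x,x^*)$ and $(y,y^*)$, apply this to $\alpha=x^*y$. After refining, we have $x^*y=0$. Then apply it to $\alpha=y^*x$ for the refined frames.
\end{proof}

\begin{proposition}\label{prop:acyclic}
The reduced homology of $X$ vanishes in every degree.
\end{proposition}

\begin{proof}
We argue by induction on the degree $k$. The case $k=-1$ holds because $X$ is nonempty. Let $z$ be a reduced $k$-cycle with $k\ge0$, let $v$ be one of its vertices, and let $v'$ refine $v$. Write $z=v*a+z_0$, where $z_0$ does not involve $v$. Then $a$ is a reduced $(k-1)$-cycle in $\lk(v)\cong X$. By induction, $a=\partial c$ for a chain $c$ in $\lk(v)\subseteq\lk(v')$. Since
\[
\partial(v'*c-v*c)=v*a-v'*a,
\]
replacing $v$ by $v'$ does not change the class of $z$.

Let $v_1,\dots,v_m$ be the vertices of $z$. Applying Lemma~\ref{lem:separate} $m$ times, we find refinements $v_i'$ of the $v_i$ and a frame $(x,x^*)$ orthogonal to every $v_i'$. The cycle $z$ is homologous to a cycle supported on the $v_i'$. That cycle lies in the link of the vertex $(xs_0,s_0^*x^*)$, so it is a boundary.
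\end{proof}

\subsection{The restriction map}

The group $G$ is transitive on the ordered $k$-simplices of $X$. The stabilizer of an unordered $k$-simplex is $G_{r_k}\times\Sym(k+1)$, where $r_k\ne0,1$ is the complementary idempotent. Let $V$ be a $\CC G$-module. By Proposition~\ref{prop:acyclic} and \cite[Chapter~VII, Section~7]{Bro}, there is a spectral sequence
\begin{equation}\label{eq:ss}
E_1^{k,l}=\bigl(H^l(G_{r_k},V)\otimes\mathrm{sgn}\bigr)^{\Sym(k+1)}\ \Longrightarrow\ H^{k+l}(G,V).
\end{equation}
Its edge map $H^n(G,V)\to E_1^{0,n}$ is restriction to a proper corner.

\begin{lemma}\label{lem:trivial}
If $G^m$ acts trivially on a complex vector space $V$, then $H^n(G^m,V)=0$ for all $m,n\ge1$.
\end{lemma}

\begin{proof}
Take $V=\CC$ in \eqref{eq:ss}. The group $\Sym(k+1)$ centralizes $G_{r_k}$, so it acts trivially on $H^l(G_{r_k},\CC)$. Because of the sign, $E_1^{k,l}=0$ for $k\ge1$. The inclusion of a proper corner therefore induces isomorphisms in complex cohomology, and hence in complex homology.

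By \eqref{eq:matrix}, each inclusion $\GL_j(L)\to\GL_{j+1}(L)$ is such an inclusion. So (L2) gives $H_n(G,\CC)=0$ for $n\ge1$. The K\"unneth and universal coefficient theorems complete the proof.
\end{proof}

\begin{proposition}\label{prop:injective}
Let $\pi$ be an admissible representation on $E$, and let $n\ge1$. Assume that $H^l(G_e,E)=0$ for all corners and all $0<l<n$. Then restriction from $H^n(G,E)$ to any proper corner is injective.
\end{proposition}

\begin{proof}
In \eqref{eq:ss} the rows $0<l<n$ vanish, so it suffices to show that $E_2^{n,0}=0$. The row $l=0$ is the complex of alternating $G$-equivariant $E$-valued cochains on $X$.

Let $\sigma=(v_0,\dots,v_k)$ be an ordered simplex, with complementary idempotent $r$. For a $(k+1)$-cochain $\varphi$, put
\[
(h\varphi)(\sigma)=Q_r\,\varphi(w,\sigma),
\]
where $w$ is any vertex of $\lk(\sigma)$. The group $G_r$ is transitive on these vertices, so the choice of $w$ does not matter. The cochain $h\varphi$ is alternating, and it is equivariant by Lemma~\ref{lem:kazhdan}(1).

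Now let $\varphi$ be a $k$-cochain with $k\ge1$. Write $\sigma_i$ for $\sigma$ with $v_i$ removed, and put $b=r-e(w)\ne0$. The vector $\varphi(w,\sigma_i)$ is fixed by $G_{b+e(v_i)}$. By \eqref{eq:product},
\[
Q_r\varphi(w,\sigma_i)=Q_{e(w)+b}Q_{b+e(v_i)}\varphi(w,\sigma_i)=Q_{r+e(v_i)}\varphi(w,\sigma_i)=(h\varphi)(\sigma_i).
\]
Since $\varphi(\sigma)$ is fixed by $G_r$, it follows that
\[
(hd\varphi)(\sigma)=Q_r\varphi(\sigma)-\sum_i(-1)^iQ_r\varphi(w,\sigma_i)=\varphi(\sigma)-(dh\varphi)(\sigma).
\]
Thus the row is exact in positive degrees.
\end{proof}

\section{Strong Banach property $(T)$ and vanishing of cohomology}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:EL}]
The case $n=3$ is Theorem~\ref{thm:projection}. For $n>3$, write $R^n=R\oplus R\oplus R^{n-2}\cong R^3$. The elementary matrices for this coarser decomposition lie in $\EL_n(R)$. They generate it, because each elementary matrix inside the third block is a commutator of two of them. Hence $\EL_n(R)\cong\EL_3(R)$.
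\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $G\cong\EL_3(L)$, the first assertion follows from Theorem~\ref{thm:EL}. Let $\varepsilon$ be as in Lemma~\ref{lem:absorb}. Representations of growth at most $\varepsilon$ on spaces in $\cE$ are admissible by Section~\ref{sec:corners}. We prove by induction on $n\ge1$ that $H^n(G,E)=0$ for every admissible representation.

Admissibility passes to corners, so the induction hypothesis gives
\begin{equation}\label{eq:induction}
H^l(G_e,E)=0\qquad(0<l<n,\ e\ne0).
\end{equation}
Take frames $(x_i,x_i^*)_{i\le3}$ and $u$ as in Proposition~\ref{prop:oblique}, with $e=1$. Put
\[
S_j=G_{e_j},\qquad S=S_1\times S_2\times S_3,\qquad R_j=Q_{1-e_j}.
\]
The group $S$ normalizes each $G_{1-e_j}$, so the $R_j$ commute with $\pi(S)$. Let $c\in H^n(G,E)$ and $\gamma=\res_Sc$. By Proposition~\ref{prop:injective}, it suffices to prove that $\res_{S_1}c=0$.

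\medskip
\noindent\textbf{Step 1. A class in $H^n(S,E)$ that vanishes on each $S_j$ is zero.}
Let $S'=S_2\times S_3$. By \eqref{eq:induction}, the inflation-restriction sequence
\[
0\to H^n(S',E^{S_1})\to H^n(S,E)\to H^n(S_1,E)
\]
is exact. Inflation followed by restriction to $S'$ is induced by the inclusion $E^{S_1}\subseteq E$. This inclusion is split $S'$-equivariantly by $Q_{e_1}$, so the composite is injective. Hence a class that vanishes on $S_1$ and on $S'$ is zero. The same argument applies to $S'=S_2\times S_3$.

\medskip
\noindent\textbf{Step 2. We have $\gamma=R_1\gamma+R_2\gamma+R_3\gamma$.}
The groups $S_i$ and $G_{1-e_i}$ commute, so Lemma~\ref{lem:kazhdan}(3) gives
\begin{equation}\label{eq:local}
R_i\res_{S_i}c=\res_{S_i}c.
\end{equation}
For $j\ne i$, the group $S_i$ acts trivially on $R_jE$. Lemma~\ref{lem:trivial} then gives $R_j\res_{S_i}c=0$. So $\gamma-\sum_jR_j\gamma$ vanishes on each $S_i$, and Step~1 applies.

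\medskip
\noindent\textbf{Step 3. The class $R_1\gamma$ vanishes on the diagonal.}
Let
\[
D=\Bigl\{1+\sum_{i=1}^3x_i(h-1)x_i^*:h\in G\Bigr\}\le S,
\]
and put $\gamma_D=\res_Dc$. The element $u$ centralizes $D$, so $\pi(u)\gamma_D=\gamma_D$. By Step~2 and Proposition~\ref{prop:oblique},
\[
R_1\gamma_D=R_1\pi(u)\gamma_D=\sum_{j=1}^3R_1\pi(u)R_j\gamma_D=3\,Q_G\gamma_D.
\]
The last class comes from $H^n(D,E^G)$, which is zero by Lemma~\ref{lem:trivial}. Thus $R_1\gamma_D=0$.

\medskip
\noindent\textbf{Step 4. Conclusion.}
The space $V=R_1E$ is a direct summand of $E$ as an $S$-module, so we may regard $R_1\gamma$ as a class in $H^n(S,V)$. The group $S'$ acts trivially on $V$. By Lemma~\ref{lem:trivial}, inflation $H^n(S_1,V)\to H^n(S,V)$ is therefore an isomorphism. Let $\gamma_1$ be the class that inflates to $R_1\gamma$.

The projection $S\to S_1$ maps $D$ isomorphically onto $S_1$, so Step~3 shows that $\gamma_1=0$. Hence $R_1\gamma=0$, and \eqref{eq:local} gives $\res_{S_1}c=0$. This completes the induction.
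\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $p=2$, so that $G$ is simple. If $E$ has nontrivial type, then $\{E\}$ is a class of type $>1$. A uniformly bounded representation has growth at most $\varepsilon$ for every $\varepsilon>0$, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ara} P.~Ara, \emph{The exchange property for purely infinite simple rings}, Proc. Amer. Math. Soc. \textbf{132} (2004).

\bibitem{ABC} P.~Ara, M.~Brustenga, and G.~Corti\~nas, \emph{$K$-theory of Leavitt path algebras}, M\"unster J. Math. \textbf{2} (2009).

\bibitem{AGP} P.~Ara, K.~R. Goodearl, and E.~Pardo, \emph{$K_0$ of purely infinite simple regular rings}, $K$-Theory \textbf{26} (2002).

\bibitem{BBBS} S.~Bader, S.~Bader, U.~Bader, and R.~Sauer, \emph{Fixed point properties and cohomology of Banach representations of arithmetic groups}, arXiv:2609.24951.

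\bibitem{BFGM} U.~Bader, A.~Furman, T.~Gelander, and N.~Monod, \emph{Property $(T)$ and rigidity for actions on Banach spaces}, Acta Math. \textbf{198} (2007).

\bibitem{BS} U.~Bader and R.~Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.

\bibitem{Ber} G.~M. Bergman, \emph{Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. \textbf{200} (1974).

\bibitem{Bou} J.~Bourgain, \emph{Vector-valued Hausdorff--Young inequalities and applications}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1317, Springer, 1988.

\bibitem{Bro} K.~S. Brown, \emph{Cohomology of Groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem{DJ} J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002).

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property $(T)$ for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010).

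\bibitem{Gar} H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. \textbf{97} (1973).

\bibitem{dLdS} T.~de Laat and M.~de la Salle, \emph{Strong property $(T)$ for higher-rank simple Lie groups}, Proc. Lond. Math. Soc. \textbf{111} (2015).

\bibitem{Laf08} V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e $(T)$}, Duke Math. J. \textbf{143} (2008).

\bibitem{Laf09} V.~Lafforgue, \emph{Propri\'et\'e $(T)$ renforc\'ee banachique et transformation de Fourier rapide}, J. Topol. Anal. \textbf{1} (2009).

\bibitem{LdSW} J.~L\'ecureux, M.~de la Salle, and S.~Witzel, \emph{Strong property $(T)$, weak amenability and $\ell^p$-cohomology in $\widetilde A_2$-buildings}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024).

\bibitem{Liao} B.~Liao, \emph{Strong Banach property $(T)$ for simple algebraic groups of higher rank}, J. Topol. Anal. \textbf{6} (2014).

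\bibitem{Mar} B.~Marchionna, \emph{Higher properties T and finiteness properties for twin building lattices}, arXiv:2611.10101.

\bibitem{Opp} I.~Oppenheim, \emph{Averaged projections, angles between groups and strengthening of Banach property $(T)$}, Math. Ann. \textbf{367} (2017).

\bibitem{Pre} R.~Preusser, \emph{On general linear groups over exchange rings}, Linear Multilinear Algebra \textbf{70} (2022).

\bibitem{dlS16} M.~de la Salle, \emph{Towards strong Banach property $(T)$ for $\SL(3,\R)$}, Israel J. Math. \textbf{211} (2016).

\bibitem{dlS19} M.~de la Salle, \emph{Strong property $(T)$ for higher-rank lattices}, Acta Math. \textbf{223} (2019).

\bibitem{SW} M.~Szymik and N.~Wahl, \emph{The homology of the Higman--Thompson groups}, Invent. Math. \textbf{216} (2019).

\bibitem{Yao} J.~Yao, \emph{Strong Banach property $(T)$ for $\SL_3(\R)$}, arXiv:2611.30842.

\end{thebibliography}

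\end{document}
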